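\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\dv}{\operatorname{\underline{dim}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
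\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Tangent spaces of affine Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real roots are weights of the tangent space to a Schubert variety in an affine flag variety, at every torus-fixed point. In simply laced types, the missing roots are exactly the weights of the minimal non-faces of a simplicial complex defined by Demazure products. The other untwisted types follow by folding. At the base point we determine the entire tangent space, including its imaginary root directions. The main ingredient is a theorem on tame preprojective algebras: the characteristic cycle of a real root vector contains every indecomposable nilpotent module of that dimension vector.
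\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a simple, simply connected complex group with Cartan subalgebra $\h$. Let $\cG=G(\C[t,t^{-1}])$, with Iwahori subgroup $\cB$, affine Weyl group $W$, and affine Kac--Moody algebra $\g$. This paper concerns the tangent space to the Schubert variety $X_w=\overline{\cB w\cB}/\cB$ at a fixed point $x\le w$. Schubert varieties in the affine Grassmannian and the other partial affine flag varieties are covered as well, since their preimages in $\cG/\cB$ are varieties $X_w$.

Apart from the directions along the cell through $x$, the tangent space is a graded subspace of $\bigoplus_{\beta\in\Phi_x}\g_{-\beta}$, where $\Phi_x=\{\beta\in\Phi^+\mid x^{-1}\beta\in\Phi^+\}$. We call $\beta\in\Phi_x$ a \emph{tangent weight} if the tangent space meets $\g_{-\beta}$ nontrivially. A real root $\beta\in\Phi_x$ with $s_\beta x\le w$ is the weight of a torus-invariant curve in $X_w$ \cite{Car}, so it is a tangent weight. The problem is to find the others.

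In finite type, Lakshmibai and Seshadri \cite{LS} showed that there are no others in type $A$, and Lakshmibai \cite{Lak} found them in the remaining classical types. Graham and Kreiman \cite{GK} used Demazure products with one letter omitted to prove that all tangent weights lie in the cone spanned by the curve weights. Polo \cite{Pol} reduced the problem to a membership question in Demazure modules, and this reduction is valid for Kac--Moody groups \cite{Kum,HLR}.

In affine type, explicit results have concerned special families. Kuttler and Lakshmibai \cite{KL} studied real and imaginary tangent directions in type $A$. For spherical Schubert varieties, Pappas and Zhou \cite{PZ} gave lower bounds, and Kisin, Pappas and Zhou \cite{KPZ} gave upper bounds from the Finkelberg--Mirkovi\'c equations. Besson, Hong and Yu \cite{BHY} recently showed that in type $E$ these equations can give too large a tangent space, even at the base point.

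Our main result decides the question for all $w$, all $x$, and all real roots. Let $I=I_0\sqcup\{0\}$ index the simple roots $\alpha_i$, and let $\delta=\sum\delta_i\alpha_i$ be the basic imaginary root. Let $W_0$ be the Weyl group of $G$, with longest element $w_0$, and let $\omega_i$, $i\in I_0$, be the fundamental weights of $G$. An \emph{extension} of $x$ is an expression
\[
y=s_{i_p}\cdots s_{i_1}\,x\,s_{i_{p+1}}\cdots s_{i_n},\qquad \ell(y)=\ell(x)+n .
\]
It determines distinct real roots in $\Phi_x$:
\[
\gamma_j=s_{i_1}\cdots s_{i_{j-1}}(\alpha_{i_j})\quad(j\le p),\qquad
\gamma_j=xs_{i_{p+1}}\cdots s_{i_{j-1}}(\alpha_{i_j})\quad(j>p).
\]
The extension is \emph{$d$-deep} if the $\gamma_j$ include all real roots of $\Phi_x$ of height at most $d$, and $y=t^{-\mu}w_0$ for a regular dominant coweight $\mu$. Such extensions always exist (Lemma \ref{l.deep}). For $z\in W_0t^{-\kappa}W_0$ with $\kappa$ dominant, set
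\[
v_i(z)=\langle\kappa-\mu,\omega_i\rangle\qquad(i\in I_0).
\]

Consider two kinds of vertices: the integers $j\in[n]=\{1,\dots,n\}$, of weight $\gamma_j$, and the pairs $(i,r)$ with $i\in I_0$ and $r\ge1$, of weight $r\delta$. The weight of a finite set $F$ of vertices is the sum of their weights. Let $w_F$ be the Demazure product of
\[
(s_{i_p},\dots,s_{i_1},\,w,\,s_{i_{p+1}},\dots,s_{i_n})
\]
after the letters $s_{i_j}$, $j\in F$, are omitted. Call $F$ a \emph{face} if
\[
v_i(w_F)\ge0\ \text{ for all } i\in I_0,\qquad v_i(w_F)\ge r\ \text{ for all }(i,r)\in F .
\]
The faces form a simplicial complex $\Delta$.

\begin{theorem}\label{t.main}
Let $G$ be simply laced and $x\le w$. Let $\beta\in\Phi_x$ be a real root of height at most $d$, and define $\Delta$ using any $d$-deep extension of $x$. Then $\beta$ is a tangent weight of $X_w$ at $x$ if and only if no minimal non-face of $\Delta$ has weight $\beta$.
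\end{theorem}

The tangent space of $X_w$ is largest at the base point $e$, and there we determine all of it. Let $B(\Lambda_i)$ be the crystal of the $i$th fundamental representation of $\g$, and let $B_w(\Lambda_i)$ be its Demazure crystal. Put $\omega_0=0$, and restrict roots to $\h$ when evaluating them on $h\in\h$.

\begin{theorem}\label{t.base}
Let $G$ be simply laced and $x=e$.
\begin{enumerate}
\item[(i)] A positive real root $\beta$ is a tangent weight if and only if, for each $i\in I$, all elements of $B(\Lambda_i)$ of weight $\Lambda_i-\beta$ lie in $B_w(\Lambda_i)$.
\item[(ii)] For $h\in\h$ and $k\ge1$, the vector $ht^{-k}$ is tangent to $X_w$ if and only if the following hold for all $i,j,l\in I$:
\begin{enumerate}
\item[(a)] $\alpha_l(h)=0$ whenever $k\delta-\alpha_l$ is not a tangent weight;
\item[(b)] $\omega_i(h)/\delta_i=\omega_j(h)/\delta_j$ whenever $B(\Lambda_i)\setminus B_w(\Lambda_i)$ has an element of weight $\Lambda_i-k\delta$ which is killed by all raising operators other than $\tilde e_j$.
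\end{enumerate}
\end{enumerate}
\end{theorem}

If $G$ is not simply laced, then $G=\tilde G^\sigma$ for a diagram automorphism $\sigma$ of a group $\tilde G$ of type $A_{2m-1}$, $D_m$ or $E_6$. We mark the objects attached to $\tilde G$ with a tilde.

\begin{theorem}\label{t.fold}
For $x\le w$ in $W$, we have $T_xX_w=T_x\tilde X_w\cap T_x(\cG/\cB)$.
\end{theorem}

Thus a real root of $\g$ is a tangent weight exactly when a root of $\tilde\g$ restricting to it is one, and Theorems \ref{t.main} and \ref{t.base} answer the same questions for every simple $G$. For $w\in W_0$ all tangent weights are real, so the entire tangent space is obtained at every fixed point. In general, however, we do not determine the imaginary directions at points $x\ne e$. Twisted loop groups and positive characteristic are also not treated.

\subsection{Outline of the proof of Theorem \ref{t.main}}
We first show that, in degrees of height at most $d$, the ideal of the transversal slice to $X_w$ at $x$ degenerates to the Stanley--Reisner ideal of $\Delta$. This adapts Knutson's degeneration \cite{Knu} to the subword complexes of \cite{KM}; see also \cite{EH}. Since $W$ has no longest element, we lengthen $x$ on both sides until only imaginary coordinates remain in low degree. It follows that $\beta$ is a tangent weight if no minimal non-face has weight $\beta$.

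The converse is the main point. A minimal non-face of weight $\beta$ gives an equation of degree $\beta$, but we need an equation with a nonzero linear term. To find one, we use the basis of $U(\n^-)$ given by characteristic cycles, which is indexed by the components of the varieties of nilpotent modules over the preprojective algebra $\Pi$. We prove:
\begin{enumerate}
\item The ideal of the slice is spanned by the dual basis elements whose modules fail a condition that we call \emph{$w$-smallness} (Proposition \ref{p.basis}).
\item Every indecomposable nilpotent $\Pi$-module of dimension vector $\beta$ lies in the characteristic cycle of a root vector of weight $-\beta$ (Theorem \ref{t.cc}).
\item A minimal non-face gives an indecomposable module which is not $w$-small (Proposition \ref{p.module}).
\end{enumerate}
The cycle in (2) is a limit of deformed fibers of the moment map, a degeneration familiar from \cite{CB,CBV}. If the moment map were flat, every module would lie in this limit. In affine type it is usually not flat, and decomposable modules can be missed (Example \ref{ex.A2}). We replace flatness by a dimension count in the deformation to the normal cone.

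\subsection{Organization of the paper}
Section \ref{s.known} collects known facts, and Section \ref{s.complex} constructs the degeneration. In these two sections $G$ is arbitrary. In Sections \ref{s.prep}--\ref{s.base}, $G$ is simply laced. Statements (1), (2) and (3) are proved in Sections \ref{s.prep}, \ref{s.cc} and \ref{s.real}, which completes the proof of Theorem \ref{t.main}. Theorems \ref{t.base} and \ref{t.fold} are proved in Sections \ref{s.base} and \ref{s.fold}. Section \ref{s.ex} gives examples.

\section{Slices and Demazure modules}\label{s.known}

In this section we fix notation and recall how tangent spaces are related to Demazure modules. Our general reference is \cite{Kum}.

Let $e_i,f_i$ be the Chevalley generators of $\g$, and let $U_\beta$ be the root subgroup of a real root $\beta$. We write $*$ for the Demazure product. If $s$ is a simple reflection and $x<sx$, the lifting property gives
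\begin{equation}\label{e.lift}
x\le w\iff sx\le s*w .
\end{equation}

Let $\cU^-\subset G(\C[t^{-1}])$ be the unipotent subgroup opposite to $\cB$. Put $N_x=\cU^-\cap x\,\cU^-x^{-1}$, with Lie algebra $\n_x=\bigoplus_{\beta\in\Phi_x}\g_{-\beta}$. The slice
\[
Y_{x,w}=X_w\cap N_xx\cB/\cB
\]
is irreducible of dimension $\ell(w)-\ell(x)$ if $x\le w$, and is empty otherwise. The open set $X_w\cap x\,\cU^-\cB/\cB$ is the product of $Y_{x,w}$ and the cell through $x$.

Let $R_x$ be the graded dual of $U(\n_x)$, viewed as a ring of functions on $N_x$. It is a polynomial ring on coordinates dual to a basis of root vectors. A coordinate on $\g_{-\beta}$ is given degree $\beta$. Let $\m$ be the ideal generated by the coordinates, and let $\cI(x,w)\subseteq R_x$ be the ideal of $Y_{x,w}$. Then $T_xY_{x,w}\subseteq\n_x$ is the common kernel of the linear terms of $\cI(x,w)$. Inversion in $\cG$ gives identifications
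\begin{equation}\label{e.inv}
R_x\cong R_{x^{-1}},\qquad \cI(x,w)\cong\cI(x^{-1},w^{-1}),
\end{equation}
which take degree $\nu$ to degree $x^{-1}\nu$.

For a dominant weight $\lambda$ of $\g$, let $V(\lambda)$ be the irreducible module, $v_{x\lambda}$ an extremal vector, and $V_w(\lambda)=U(\mathfrak b)v_{w\lambda}$ the Demazure module. We say $\lambda$ is \emph{large} if all $\langle\lambda,\alpha_i^\vee\rangle$ are sufficiently large. We write $U(\n_x)_\nu$ for the space of weight $-\nu$. The following is a form of Polo's criterion.

\begin{lemma}\label{l.polo}
Fix $\nu$ and let $\lambda$ be large. Then $u\mapsto uv_{x\lambda}$ is injective on $U(\n_x)_\nu$, and $u$ annihilates $\cI(x,w)_\nu$ if and only if $uv_{x\lambda}\in V_w(\lambda)$.
\end{lemma}

\begin{proof}
For large $\lambda$, the map $U(x\n^-)_\nu\to V(\lambda)_{x\lambda-\nu}$ is bijective. Hence the functions of degree $\nu$ on $x\,\cU^-\cB/\cB$ are exactly the matrix coefficients $n\mapsto\phi(nv_{x\lambda})$ with $\phi\in V(\lambda)_{x\lambda-\nu}^*$. Such a function vanishes on $X_w$ if and only if $\phi$ kills $V_w(\lambda)$, the span of the cone over $X_w$. By the product decomposition, these functions restrict onto $\cI(x,w)_\nu$.
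\end{proof}

\begin{corollary}\label{c.delta}
Let $\beta\in\Phi_x$ be real and $r\ge0$. If $\beta+r\delta$ is a tangent weight, then so is $\beta$.
\end{corollary}

\begin{proof}
For $r>0$, the space $\g_{r\delta}$ kills $v_{x\lambda}$ and preserves $V_w(\lambda)$, and $[\g_{r\delta},\g_{-\beta-r\delta}]=\g_{-\beta}$.
\end{proof}

Let $W_{(i)}$ be the finite group generated by the $s_l$ with $l\ne i$. The next two results are needed only for Theorems \ref{t.base} and \ref{t.fold}.

\begin{theorem}\label{t.known}
\
\begin{enumerate}
\item[(i)] Scheme-theoretic intersections of Schubert varieties are reduced.
\item[(ii)] If $w$ is maximal in $wW_{(i)}$, then $\xi\in\g$ gives a tangent vector to $X_w$ at $e$ if and only if $\xi v_{\Lambda_i}\in V_w(\Lambda_i)$.
\end{enumerate}
\end{theorem}

Part (i) follows from compatible Frobenius splitting \cite{KuS}. For (ii), apply \cite[Corollary 4.3]{HLR} to the image of $X_w$ in the partial flag variety of $W_{(i)}$.

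\section{A two-sided subword complex}\label{s.complex}

In this section we relate $\cI(x,w)$ to $\Delta$ and prove one direction of Theorem \ref{t.main}.

\begin{lemma}\label{l.deep}
Every $x\in W$ has a $d$-deep extension.
\end{lemma}

\begin{proof}
View the real roots as affine functions, so that the positive roots are positive on the base alcove $\mathbf A$. The element $t^\nu$ acts as translation by $-\nu$. Choose $q\in\mathbf A$ and $q'\in x\mathbf A$ with $q'-q$ regular, and let $u\in W_0$ take the dominant chamber to the chamber of $q'-q$. Choose $\nu$ in the coroot lattice, in this chamber and far from its walls. Put $a=(t^\nu u)^{-1}$ and $b=x^{-1}t^{-\nu}uw_0$.

The alcoves $a^{-1}\mathbf A$ and $xb\mathbf A$ have vertices $-\nu$ and $\nu$ respectively. So every real root is monotone along a broken line from $a^{-1}\mathbf A$ through $q$ and $q'$ to $xb\mathbf A$. Hence $\ell(axb)=\ell(a)+\ell(x)+\ell(b)$, and reduced words for $a$ and $b$ give an extension with $y=t^{-2u^{-1}\nu}w_0$. The $\gamma_j$ are the roots of $\Phi_x$ whose walls separate $a^{-1}\mathbf A$ from $xb\mathbf A$. For $\nu$ far enough from the walls, these include all real roots of $\Phi_x$ of height at most $d$.
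\end{proof}

\subsection{One step}
Let $s=s_\alpha$ be a simple reflection with $x<sx$, and let $\dot s\in\cG$ represent it. Then $N_x=U_{-\alpha}H$, where $H=\dot s^{-1}N_{sx}\dot s$. Accordingly $R_x=R_{sx}[\tau]$, where $\tau$ is the coordinate on $U_{-\alpha}$ and the grading of $R_{sx}$ is twisted by $s$. The following is the analogue of the inductive step of \cite{Knu}.

\begin{lemma}\label{l.step}
We have $\cI(x,w)\cap R_{sx}=\cI(sx,s*w)$. For $m\ge1$, the coefficients of $\tau^m$ in the elements of $\cI(x,w)$ of $\tau$-degree at most $m$ form the ideal $\cI(sx,w)$.
\end{lemma}

\begin{proof}
By \eqref{e.lift} we may assume $x\le w$. We have $Y_{x,s*w}=U_{-\alpha}\dot s^{-1}Y_{sx,s*w}$, and $U_{-\alpha}Y_{x,w}$ is dense in this variety. Density is clear if $sw<w$. If $sw>w$, it holds because $Y_{x,w}$ is a divisor in $Y_{x,sw}$ which is not $U_{-\alpha}$-stable. This proves the first assertion.

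Let $g=\sum_{k\le m}\tau^kg_k\in\cI(x,w)$, and let $h\in H$ satisfy $\dot shx\cB\in X_w$. A computation in $SL_2$ gives $u_{-\alpha}(c)u_\alpha(-1/c)\in\cB\dot s$ for $c\ne0$. Therefore
\[
u_{-\alpha}(c)\,u_\alpha(-1/c)\,hx\cB\in X_w .
\]
The set $Hx\cB=\dot s^{-1}\cU^-\dot sx\cB$ is $U_\alpha$-stable. So $u_\alpha(-1/c)hx\cB=h_cx\cB$, where $h_c\in H$ tends to $h$ as $c\to\infty$. From $\sum_k c^kg_k(h_c)=0$ we obtain $g_m(h)=0$. Thus $g_m\in\cI(sx,w)$.

To see that all of $\cI(sx,w)$ arises, we compare Hilbert series. Let $\chi_{x,w}$ be the character of the local ring of $X_w$ at $x$. Kumar's formula for $\chi_{x,w}$ in terms of Demazure operators \cite[\S12.1]{Kum} gives
\[
s\chi_{sx,s*w}=\chi_{x,s*w}=\frac{\chi_{x,w}}{1-e^{\alpha}}+\frac{s\chi_{sx,w}}{1-e^{-\alpha}} .
\]
Write $\chi_{x,w}=C_xP_{x,w}$, where $C_x$ is the character of the cell and $P_{x,w}$ is the Hilbert series of $R_x/\cI(x,w)$. Since $sC_{sx}=C_x/(1-e^\alpha)$, we get
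\[
P_{x,w}=sP_{sx,s*w}+\frac{e^\alpha}{1-e^\alpha}\,sP_{sx,w}.
\]
Hence the inclusions above are equalities.
\end{proof}

By \eqref{e.inv}, the same lemma holds when $x<xs$, with $xs$ and $w*s$ in place of $sx$ and $s*w$. In that case $N_x=N_{xs}U_{-x\alpha}$, and $\tau$ has degree $x\alpha$.

\subsection{The end of a deep extension}
Fix a $d$-deep extension with $y=t^{-\mu}w_0$. Iterating the above decompositions gives
\[
R_x=R_y[\tau_1,\dots,\tau_n],\qquad \deg\tau_j=\gamma_j .
\]
Give $R_y$ the grading induced from $R_x$, and call a degree \emph{low} if its height is at most $d$. Since $\mu$ is regular, $y$ is minimal in $W_0yW_0$. Therefore $y\le z$ if and only if $v_i(z)\ge0$ for all $i\in I_0$.

Let $D_i$ be the matrix coefficient of the highest weight vector against itself in the representation of $G$ with highest weight $\omega_i$. For $n\in N_y$ write
\[
D_i(n)=1+\sum_{r\ge1}A_{i,r}(n)\,t^{-r}.
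\]

\begin{lemma}\label{l.end}
In low degrees, $R_y$ is the polynomial ring on the $A_{i,r}$. If $y\le z$, then in low degrees $\cI(y,z)$ is generated by the $A_{i,r}$ with $r>v_i(z)$.
\end{lemma}

\begin{proof}
By depth, every coordinate of $R_y$ of low degree is imaginary. The function $A_{i,r}$ has degree $r\delta$ and linear term $ht^{-r}\mapsto\omega_i(h)$. This proves the first assertion.

Let $z\in W_0t^{-\kappa}W_0$ with $\kappa$ dominant. If $ny\cB\in X_z$, then $D_i(nt^{-\mu})$ has a pole of order at most $\langle\kappa,\omega_i\rangle$ at $t=0$. Hence $A_{i,r}\in\cI(y,z)$ for $r>v_i(z)$.

Suppose that a polynomial $g$ in the remaining $A_{i,r}$ lies in $\cI(y,z)$. For $l\in I_0$, the functions $D_i$ are invariant under $U_{-\alpha_l}$ on the left. They are invariant under $U_{-y\alpha_l}$ on the right, because $-y\alpha_l$ restricts to a positive root of $G$. By the first assertion of Lemma \ref{l.step}, $g$ lies in $\cI(y,s_l*z)$ and in $\cI(y,z*s_l)$. So we may assume that $z$ is maximal in $W_0zW_0$.

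Then $Y_{y,z}$ contains the affine Grassmannian slice at $t^{-\mu}$ in the closure of the $G(\C[t])$-orbit of $t^{-\kappa}$. On this slice, the $A_{i,r}$ with $r\le v_i(z)$ are algebraically independent. Indeed, they are the coordinates of the factorization morphism of a zastava space, pulled back by a birational morphism from the slice; see \cite[\S2]{BF} and \cite[\S2]{KWWY}. Hence $g=0$.
\end{proof}

\begin{proposition}\label{p.easy}
Let $x\le w$, and let $\beta\in\Phi_x$ have height at most $d$. If no minimal non-face of $\Delta$ has weight $\beta$, then $\g_{-\beta}\subseteq T_xY_{x,w}$.
\end{proposition}

\begin{proof}
Order the monomials $\tau^{\mathbf m}$ lexicographically with $\tau_1>\dots>\tau_n$, and take initial terms with coefficients in $R_y$. Write $\cI=\cI(x,w)$. Applying Lemma \ref{l.step} $n$ times gives
\[
\ini\cI=\bigoplus_{\mathbf m}\tau^{\mathbf m}\,\cI(y,w_{\operatorname{supp}\mathbf m}).
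\]
By Lemma \ref{l.end}, in low degrees this is the Stanley--Reisner ideal of $\Delta$ in the variables $\tau_j$ and $A_{i,r}$. The hypothesis gives $(\ini\cI)_\beta=(\m\ini\cI)_\beta$. Hence $\cI_\beta=(\m\cI)_\beta\subseteq\m^2$.
\end{proof}

\section{Preprojective algebras and the ideal of a slice}\label{s.prep}

From here through Section \ref{s.base}, $G$ is simply laced. In this section we describe a basis of $\cI(x,w)$ in terms of modules.

\subsection{Small modules}
Let $\Pi$ be the preprojective algebra of the affine Dynkin diagram, with idempotents $\varepsilon_i$ and one-dimensional modules $S_i$. Unless stated otherwise, modules are finite-dimensional nilpotent left modules, and tensor products are over $\Pi$.

Let $J_i=\Pi(1-\varepsilon_i)\Pi$. For a reduced word $w=s_{j_1}\cdots s_{j_l}$, put $J_w=J_{j_l}\cdots J_{j_1}$. Let $\cC_x$ be the category of modules $M$ with $\Tor_1(J_x,M)=0$. We use the following facts from \cite{BIRS}, \cite[\S5]{BKT}, \cite{ORT} and \cite{ST}.

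\begin{enumerate}
\item[(P1)] The ideal $J_w$ depends only on $w$, and $J_w\subseteq J_x$ if and only if $x\le w$. We have $J_wJ_i=J_{s_i*w}$. If $w<s_iw$, multiplication $J_w\otimes J_i\to J_{s_iw}$ is an isomorphism, and this also holds for the derived tensor product.
\item[(P2)] On either side, $J_x$ is a tilting module of projective dimension at most one with endomorphism ring $\Pi$. The category $\cC_x$ is closed under submodules and extensions, and it contains every module that embeds in some $\Hom(J_x,L)$. For $M\in\cC_x$,
\[
\Hom(J_x,J_x\otimes M)=M,\quad \Ext^1(J_x,J_x\otimes M)=0,\quad \dv(J_x\otimes M)=x^{-1}\dv M .
\]
\item[(P3)] Let $K=K(\lambda)$ be the (infinite-dimensional) injective hull of $\bigoplus_iS_i^{\langle\lambda,\alpha_i^\vee\rangle}$, and let $K_x$ be its submodule annihilated by $J_x$. Then $K/K_x=\Hom(J_x,K)$, and $K_x$ is the only submodule of $K$ of dimension vector $\lambda-x\lambda$.
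\end{enumerate}

\begin{definition}
A module $M\in\cC_x$ is \emph{$w$-small} (at $x$) if $x\le w$ and the natural map $J_w\otimes M\to J_x\otimes M$ is zero.
\end{definition}

A direct sum is $w$-small exactly when its summands are. The zero module is $w$-small exactly when $x\le w$. For $x=e$, smallness means $J_wM=0$.

\subsection{The basis of characteristic cycles}
Fix an acyclic orientation $Q$ of the diagram. Let $E_\nu$ be the space of representations of $Q$ of dimension vector $\nu$, with its action of $G_\nu=\prod GL(\nu_i)$. The variety $\cN_\nu\subset T^*E_\nu$ of nilpotent $\Pi$-modules has pure dimension $\dim E_\nu$ \cite{Lus}. Let $\Irr(\nu)$ be its set of components. By semicontinuity, $\cN_\nu\cap\cC_x$ is open in $\cN_\nu$. On this open set the spaces $J_x\otimes M$ form a vector bundle, so $w$-smallness is a closed condition there.

Let $U=U(\n^-)$. There is an embedding $\iota$ of $U$ in the Hall algebra of constructible functions on the spaces $E_\nu$ \cite{Lus}. It sends $f_i$ to the characteristic function of $S_i$. In a product, the right factor is evaluated on subrepresentations. Write $\CC(u)$ for the characteristic cycle of $\iota(u)$. We use the following facts.

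\begin{enumerate}
\item[(C1)] The map $\CC$ is an isomorphism from $U_\nu$ onto the vector space with basis $\Irr(\nu)$. Each module in the support of $\CC(uu')$ has a submodule in the support of $\CC(u')$ whose quotient is in the support of $\CC(u)$. See \cite{Lus,KS} and \cite[Theorems 1.1--1.3]{Hen}.
\item[(C2)] The components form the crystal $B(\infty)$ \cite{KS}. We have $\tilde e_i^{\,m}Z\ne0$ if and only if a general module of $Z$ has quotient $S_i^m$. If $\tilde e_iZ=0$, a general module of $\tilde f_iZ$ has a unique submodule with quotient $S_i$, and this submodule is general in $Z$.
\item[(C3)] The crystal $B(\lambda)$ consists of the $Z$ whose general module embeds in $K(\lambda)$. The Demazure crystal $B_w(\lambda)$ consists of those whose general module is also annihilated by $J_w$ \cite{Sav,ST}. It has $\dim V_w(\lambda)$ elements \cite{Kas}.
\end{enumerate}

Define $b_Z\in U$ by $\CC(b_Z)=[Z]$, and let $\{c_Z\}$ be the dual basis.

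\begin{lemma}\label{l.bases}
The space $f_iU$ is spanned by the $b_Z$ with $\tilde e_iZ\ne0$. The vectors $b_Zv_\lambda$ with $Z\in B(\lambda)$ form a basis of $V(\lambda)$, and $b_Zv_\lambda=0$ for all other $Z$. Those with $Z\in B_w(\lambda)$ form a basis of $V_w(\lambda)$.
\end{lemma}

\begin{proof}
By (C1), $f_i^mU$ lies in the span of the $b_Z$ with $\tilde e_i^{\,m}Z\ne0$. In each weight the two spaces have the same dimension, so they are equal. Dually, $Uf_i^m$ is spanned by the $b_Z$ whose general module contains $S_i^m$. The second assertion follows, since $V(\lambda)=U/\sum_iUf_i^{\langle\lambda,\alpha_i^\vee\rangle+1}$.

For a reduced word $w=s_{j_1}\cdots s_{j_l}$, the space $V_w(\lambda)$ is spanned by the vectors $f_{j_1}^{m_1}\cdots f_{j_l}^{m_l}v_\lambda$. By (C1), the characteristic cycles of these monomials are supported on modules annihilated by $J_w$. The last assertion now follows from (C3) by comparing dimensions.
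\end{proof}

Let $\Irr_x(\nu)$ be the set of components of $\cN_\nu$ which meet $\cC_x$.

\begin{proposition}\label{p.basis}
The restrictions to $U(\n_x)$ of the $c_Z$, $Z\in\Irr_x(\nu)$, form a basis of $(R_x)_\nu$. Those for which a general module of $Z$ is not $w$-small form a basis of $\cI(x,w)_\nu$.
\end{proposition}

\begin{proof}
Let $\lambda$ be large. Consider the variety of pairs consisting of $M\in\cN_\nu$ and an embedding $M\to K/K_x$. It is a principal $G_\nu$-bundle over the Grassmannian $\Gr_\nu(K/K_x)$ of submodules. By (P2) and (P3), every such $M$ lies in $\cC_x$, and
\begin{equation}\label{e.adj}
\Hom(M,K/K_x)=\Hom(J_x\otimes M,K)
\end{equation}
has constant dimension on $\cN_\nu\cap\cC_x$. So the variety of pairs is also open in a vector bundle over $\cN_\nu\cap\cC_x$. It meets every fiber, since $J_x\otimes M$ embeds in $K$. Hence the components of $\Gr_\nu(K/K_x)$ correspond to $\Irr_x(\nu)$. In the same way, the components of the Grassmannians of $K$ correspond to $B(\lambda)$.

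Write $v_{x\lambda}=uv_\lambda$ with $u\in U_{\lambda-x\lambda}$, and expand $b_Zv_{x\lambda}=b_Zuv_\lambda$ in the basis of Lemma \ref{l.bases}. Suppose $b_{Z'}v_\lambda$ occurs. By (C1) and (P3), a general submodule $L\subset K$ in the component $Z'$ contains $K_x$, and $L/K_x\in Z$. Thus $Z'$ is a component of $\Gr_\nu(K/K_x)$, namely the one corresponding to $Z$. It follows that $b_Zv_{x\lambda}=0$ for $Z\notin\Irr_x(\nu)$, and that the other $b_Zv_{x\lambda}$ are multiples of distinct basis vectors.

These multiples are nonzero. Indeed, the annihilator of $v_{x\lambda}$ in $U_\nu$ lies in $\sum U\g_{-\gamma}$, summed over the positive roots $\gamma$ with $x^{-1}\gamma<0$. By (C1), the characteristic cycles of its elements are supported on modules having a submodule of such a dimension vector $\gamma$. By (P2), these modules are not in $\cC_x$. The annihilator is therefore spanned by the $b_Z$ with $Z\notin\Irr_x(\nu)$. Since it is complementary to $U(\n_x)_\nu$, the first assertion follows.

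For the second we may assume $x\le w$. For $Z\in\Irr_x(\nu)$, the vector $b_Zv_{x\lambda}$ lies in $V_w(\lambda)$ if and only if the general $L$ above lies in $K_w$. This says that, for general $M\in Z$, a general map $M\to K/K_x$, and hence every map, has image in $K_w/K_x$. By \eqref{e.adj}, this is equivalent to $w$-smallness. Now apply Lemma \ref{l.polo}.
\end{proof}

\section{The characteristic cycle of a real root vector}\label{s.cc}

In this section we prove the main technical result of the paper. Fix a positive real root $\beta=\sum\beta_i\alpha_i$ and a nonzero $f_\beta\in\g_{-\beta}$.

Order $I$ so that $\beta_i/\delta_i$ is weakly decreasing, and orient each edge from the earlier vertex to the later one. We call such an orientation \emph{adapted to $\beta$}. It is acyclic, and its Euler form satisfies
\[
2\langle\delta,\beta\rangle_Q=\sum_{i\to j}(\beta_i\delta_j-\delta_i\beta_j)>0,
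\]
since $\beta$ is not proportional to $\delta$. Thus $\beta$ has nonzero defect.

\begin{theorem}\label{t.cc}
Let $Q$ be adapted to $\beta$. Then every indecomposable module in $\cN_\beta$ lies in the support of $\CC(f_\beta)$.
\end{theorem}

Write $E=E_\beta$ and $D=\dim E$. Let $\mathfrak s\subset\operatorname{Lie}G_\beta$ be the subspace of total trace zero. Since $\beta$ is real, $\dim\mathfrak s=D$. Let
\[
\psi\colon T^*E\to\mathfrak s,\qquad \psi=\sum_{a\in Q}[a,a^*],
\]
be the moment map. We regard a vector $\zeta\in\C^I$ with $\zeta\cdot\beta=0$ as the element $(\zeta_i\cdot\mathrm{id})$ of $\mathfrak s$.

\begin{lemma}\label{l.limit}
There is such a $\zeta$, with $\zeta\cdot\delta\ne0$, for which the support of $\CC(f_\beta)$ is the fiber over $c=0$ of the closure of $\{(q,c)\in T^*E\times\C^\times\mid\psi(q)=c\zeta\}$.
\end{lemma}

\begin{proof}
Since $\beta$ has nonzero defect, the unique indecomposable representation of $Q$ of dimension vector $\beta$ is preprojective or preinjective. Its orbit $\cO$ is therefore open in $E$ and isomorphic to $G_\beta/\C^\times$. By torus localization of Euler characteristics, the value of $\iota(u)$ on a direct sum is computed by the coproduct of $u$. Hence the primitive element $f_\beta$ vanishes on decomposable representations (cf.\ \cite{Rie}), and $\iota(f_\beta)$ is a nonzero multiple of $1_\cO$.

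Since $\cO$ is affine, its complement is a hypersurface. The equations $\phi_j$ of its components are semi-invariants. Every unit on $\cO$ is a scalar times a Laurent monomial in the $\phi_j$, so their weights generate the character group of $G_\beta/\C^\times$. Neither $\delta$ nor any dimension vector $\nu$ with $0<\nu<\beta$ is proportional to $\beta$. So there is a product $\phi=\prod\phi_j^{m_j}$, with all $m_j>0$, whose weight $\zeta$ pairs nontrivially with each of these vectors.

Suppose $\psi(q)=c\zeta$ with $c\ne0$. Then $\zeta$ is orthogonal, under the trace form, to the endomorphisms of the representation of $Q$ underlying $q$. Applied to idempotents, this shows that the representation is indecomposable. Hence $\psi^{-1}(c\zeta)$ lies over $\cO$. Up to the sign of $c$, it is the graph of $c\,d\log\phi$. By Ginzburg's theorem \cite{Gin} (see also \cite{SV}), the characteristic cycle of $1_\cO$ is, up to sign, the limit of these graphs as $c\to0$.
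\end{proof}

Let $\mathcal M\subset T^*E\times\mathfrak s\times\C$ be the closure of
\[
\{(q,\eta,c)\mid c\ne0,\ \psi(q)=c\eta\}.
\]
This is the deformation to the normal cone of $\psi^{-1}(0)$. It is irreducible of dimension $2D+1$.

\begin{lemma}\label{l.nilp}
If $(q,\zeta,0)\in\mathcal M$, then $q\in\cN_\beta$.
\end{lemma}

\begin{proof}
Since $\psi(q)=0$, the point $q$ is a $\Pi$-module. Suppose it is not nilpotent. The algebra $\Pi$ is Morita equivalent to the skew group algebra of a finite subgroup of $SL_2$ acting on the plane \cite{CBH}. In particular, it is finite over its center, and its simple modules other than the $S_i$ have dimension vector $\delta$. So some homogeneous central element $z$ of positive degree does not act nilpotently on $q$. Let $\pi$ be the projection onto the direct summand on which $z$ is invertible. This summand has dimension vector $r\delta$ with $r\ge1$, and therefore
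\begin{equation}\label{e.trace}
\tr(\pi\zeta)=r\,\zeta\cdot\delta\ne0 .
\end{equation}

Choose a sequence $(q_k,\eta_k,c_k)\to(q,\zeta,0)$ with $c_k\ne0$ and $\psi(q_k)=c_k\eta_k$. Lift $z$ to a combination $\hat z$ of closed paths in the double of $Q$, and evaluate all paths at $q_k$. For each arrow $a$ of the double, $[\hat z,a]$ lies in the ideal generated by the preprojective relation. Hence $[\hat z,a]=O(c_k)$.

Let $\pi_k$ be the spectral projection of $\hat z(q_k)$ for the eigenvalues outside a small fixed disc about $0$. Its expression as a contour integral of the resolvent shows that $\pi_k\to\pi$ and $[\pi_k,a]=O(c_k)$. So $\pi_ka(1-\pi_k)$ and $(1-\pi_k)a\pi_k$ are $O(c_k)$. Since $\tr(\pi_ka\pi_ka^*)=\tr(\pi_ka^*\pi_ka)$, we obtain
\begin{align*}
c_k\tr(\pi_k\eta_k)&=\sum_{a\in Q}\tr\big(\pi_k[a,a^*]\big)\\
&=\sum_{a\in Q}\tr\big(\pi_ka(1-\pi_k)a^*\pi_k-\pi_ka^*(1-\pi_k)a\pi_k\big)=O(c_k^2).
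\end{align*}
Dividing by $c_k$ and passing to the limit contradicts \eqref{e.trace}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.cc}]
Let $M\in\cN_\beta$ be indecomposable. Every endomorphism of $M$ is a scalar plus a nilpotent endomorphism, so $\zeta$ is orthogonal to $\End(M)$. The orthogonal complement of $\End(M)$ is the image of $d\psi_M$. Choose $q'$ with $d\psi_M(q')=\zeta$. Then
\[
\psi(M+cq')=c\,\big(\zeta+c\,\psi(q')\big),
\]
and so $(M,\zeta,0)\in\mathcal M$.

The subset $\mathcal M\cap\{\eta=\zeta\}$ is cut out of $\mathcal M$ by $D$ equations. Hence a component of it through $(M,\zeta,0)$ has dimension at least $D+1$. By Lemma \ref{l.nilp}, the part of this component where $c=0$ has dimension at most $\dim\cN_\beta=D$. The points with $c\ne0$ are therefore dense in the component. Lemma \ref{l.limit} completes the proof.
\end{proof}

\begin{corollary}\label{c.small}
If a real root $\beta\in\Phi_x$ is a tangent weight of $X_w$ at $x$, then every indecomposable $M\in\cC_x$ of dimension vector $\beta$ is $w$-small.
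\end{corollary}

\begin{proof}
Use an orientation adapted to $\beta$. By Theorem \ref{t.cc}, $M$ lies in a component $Z$ with $c_Z(f_\beta)\ne0$. Then $Z\in\Irr_x(\beta)$ and $c_Z\notin\cI(x,w)$. By Proposition \ref{p.basis}, a general module of $Z$ is $w$-small. This condition is closed in $Z\cap\cC_x$, so it holds for $M$.
\end{proof}

\section{From minimal non-faces to indecomposable modules}\label{s.real}

In this section we finish the proof of Theorem \ref{t.main}. We construct a module by passing from $y$ back to $x$ one letter at a time, using reflection functors as in the theory of Lusztig data \cite{BKT}.

\begin{lemma}\label{l.reflect}
Let $s=s_i$ with $x<sx$. Let $M^+\in\cC_{sx}$, and put $M'=J_i\otimes M^+$.
\begin{enumerate}
\item[(i)] We have $M'\in\cC_x$, $\dv M'=s\dv M^+$, and $\End M'=\End M^+$.
\item[(ii)] The module $M'$ is $w$-small at $x$ if and only if $M^+$ is $(s*w)$-small at $sx$.
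\item[(iii)] The module $S_i$ lies in $\cC_x$. It is $w$-small at $x$ if and only if $sx\le w$.
\item[(iv)] All extensions $0\to M'\to M\to S_i\to0$ are $w$-small at $x$ if and only if $M^+$ is $w$-small at $sx$.
\item[(v)] If $M^+$ is indecomposable, so is every nonsplit extension $M$ as in (iv).
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The complex $J_x\otimes^L(J_i\otimes^LM^+)=J_{sx}\otimes^LM^+$ is concentrated in degree zero. The functor $J_x\otimes^L-$ is an equivalence, and $J_x$ has projective dimension at most one. Hence $\Tor_1(J_i,M^+)=0$ and $\Tor_1(J_x,M')=0$. The rest follows from (P2), which also gives $M^+=\Hom(J_i,M')$.

(ii) In $J_x\otimes M'=J_{sx}\otimes M^+$, the image of $J_w\otimes M'$ equals the image of $J_wJ_i\otimes M^+$. Now use (P1) and \eqref{e.lift}.

(iii) Since $S_i=\Pi/J_i$, (P1) gives $\Tor_1(J_x,S_i)=0$ and $J_x\otimes S_i=J_x/J_{sx}$.

(iv) If $sx\not\le w$, then neither $M^+$ nor the split extension is $w$-small. Suppose $sx\le w$. An extension $M$ has a natural map $\theta_M\colon M\to\Hom(J_i,M')=M^+$, given by $m\mapsto(a\mapsto am)$. The map $J_w\otimes M\to J_x\otimes M$ factors as
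\[
J_w\otimes M\xrightarrow{\,1\otimes\theta_M\,}J_w\otimes M^+\longrightarrow J_{sx}\otimes M^+=J_x\otimes M'\longrightarrow J_x\otimes M .
\]
The last arrow is injective by (iii). It remains to observe that every $m^+\in M^+$ lies in the image of some $\theta_M$. Indeed, take for $M$ the pushout of $0\to J_i\to\Pi\to S_i\to0$ along $m^+$.

(v) We have $J_iM=M'$. If $M=L\oplus L'$, we may thus assume that $J_iL'=L'$ and $M'=J_iL\oplus L'$. Since $M'$ is indecomposable, either $L'=0$, or $L'=M'$ and the extension splits.
\end{proof}

To use this lemma on the right, we need the counterpart of \eqref{e.inv}. Reversal of paths is an anti-automorphism of $\Pi$ which takes $J_w$ to $J_{w^{-1}}$. For $M\in\cC_x$, use it to regard the linear dual $M^\dagger=(J_x\otimes M)^*$ as a left module.

\begin{lemma}\label{l.dual}
The functor $M\mapsto M^\dagger$ is a duality between $\cC_x$ and $\cC_{x^{-1}}$, and $\dv M^\dagger=x^{-1}\dv M$. The module $M$ is $w$-small if and only if $M^\dagger$ is $w^{-1}$-small.
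\end{lemma}

\begin{proof}
For a module $L$ we have $\Tor_k(L^*,J_x)^*=\Ext^k(J_x,L)$. With $L=J_x\otimes M$, (P2) gives $M^\dagger\in\cC_{x^{-1}}$ and $M^{\dagger\dagger}=M$. Both smallness conditions say that $x\le w$ and that the pairing $L^*\otimes J_w\otimes M\to\C$ is zero.
\end{proof}

Thus Lemma \ref{l.reflect} has a version for $x<xs$. In that version $\dv M'=\dv M^+$, and the modules $M$ have dimension vector $\dv M^++x\alpha_i$.

\begin{proposition}\label{p.module}
Let $x\le w$. Let $F$ be a minimal non-face of $\Delta$ whose weight is a real root $\beta$ of height at most $d$. Then for some $k\ge0$ there is an indecomposable module in $\cC_x$ of dimension vector $\beta-k\delta$ which is not $w$-small.
\end{proposition}

\begin{proof}
Let $x=x_0<x_1<\dots<x_n=y$ be the stages of the extension. Define $w_F^j$ in the same way as $w_F$, but using only the letters $s_{i_1},\dots,s_{i_j}$. By descending induction we construct $M_j\in\cC_{x_j}$, either zero or indecomposable, such that
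\begin{equation}\label{e.ind}
M_j\text{ is not $w_F^j$-small, but is $w_{F\setminus\{l\}}^j$-small for each } l\in F\cap[j].
\end{equation}

If $F\subseteq[n]$, take $M_n=0$. Then \eqref{e.ind} holds because $F$ is a minimal non-face.

Otherwise, by minimality, $F$ contains exactly one vertex $(i,r)$. By Lemma \ref{l.end},
\[
A_{i,r}\in\cI(y,w_F),\qquad A_{i,r}\notin\sum_{l\in F\cap[n]}\cI(y,w_{F\setminus\{l\}}).
\]
By Proposition \ref{p.basis}, these ideals are spanned by subsets of one basis. So some component in $\Irr_y(r\delta)$ has a general module satisfying \eqref{e.ind}. Let $M_n$ be an indecomposable summand of it which is not $w_F$-small. By the same proposition, the dimension vectors of $M_n$ and of its complement are degrees of nonzero elements of $R_y$. The product of these elements has the low degree $r\delta$, so Lemma \ref{l.end} gives $\dv M_n=r'\delta$ with $1\le r'\le r$.

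Now suppose $M_j$ is given. By Lemma \ref{l.dual} we may assume $x_j=sx_{j-1}$, where $s=s_{i_j}$. Apply Lemma \ref{l.reflect} with $M^+=M_j$. If $j\notin F$, take $M_{j-1}=M'$. Then \eqref{e.ind} follows from part (ii).

If $j\in F$, put $u=w_F^j=w_F^{j-1}$. By part (iv), some extension $M$ of $S_{i_j}$ by $M'$ is not $u$-small, and every such extension is $w_{F\setminus\{l\}}^{j-1}$-small for $l\in F\cap[j-1]$. Take $M_{j-1}=M$. We must check that $M$ is indecomposable. This is clear if $M_j=0$.

If $M_j\ne0$, then by construction $F\not\subseteq[j]$, so $F\cap[j]$ is a face. Thus $y\le w_{F\cap[j]}$, which by \eqref{e.lift} and its right-hand version means $x_j\le u$. By part (iii), $S_{i_j}$ is $u$-small. Since $w_{F\setminus\{j\}}^j=s*u$, part (ii) shows that $M'$ is $u$-small as well. Hence $M$ is nonsplit, and it is indecomposable by part (v).

The module $M_0$ is not $w$-small, and $\dv M_0=\dv M_n+\sum_{j\in F\cap[n]}\gamma_j$ has the required form.
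\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
If no minimal non-face has weight $\beta$, apply Proposition \ref{p.easy}. Otherwise take the module of Proposition \ref{p.module}. Its dimension vector $\beta-k\delta$ is a real root, and it lies in $\Phi_x$ by (P2). By Corollary \ref{c.small} it is not a tangent weight. By Corollary \ref{c.delta}, neither is $\beta$.
\end{proof}

\section{The tangent space at the base point}\label{s.base}

In this section we prove Theorem \ref{t.base}. The imaginary directions are detected by applying Theorem \ref{t.cc} to neighboring real roots.

Let $w^i$ and $w^{ij}$ be the maximal elements of $wW_{(i)}$ and $W_{(j)}wW_{(i)}$ respectively. By Deodhar's criterion \cite[Theorem 2.6.1]{BB}, $X_w$ is the intersection of the $X_{w^i}$, and also of the $X_{w^{ij}}$. Theorem \ref{t.known}(i) then gives
\begin{equation}\label{e.cap}
T_eX_w=\bigcap_iT_eX_{w^i}=\bigcap_{i,j}T_eX_{w^{ij}} .
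\end{equation}

\begin{proof}[Proof of Theorem \ref{t.base}(i)]
A general module of $Z\in B(\Lambda_i)$ of weight $\Lambda_i-\beta$ has simple socle, so it is indecomposable. If $\beta$ is a tangent weight, then $Z\in B_w(\Lambda_i)$ by Corollary \ref{c.small} and (C3). Conversely, the condition on crystals implies that $f_\beta v_{\Lambda_i}\in V_w(\Lambda_i)=V_{w^i}(\Lambda_i)$ for all $i$. Now use Theorem \ref{t.known}(ii) and \eqref{e.cap}.
\end{proof}

Let $h_l\in\h$ be the image of $\alpha_l^\vee$, so that $\sum_{l\in I}\delta_lh_l=0$. For $i\ne j$, the form
\[
\omega_{ij}=\omega_i/\delta_i-\omega_j/\delta_j
\]
spans the annihilator of the $h_l$ with $l\ne i,j$.

\begin{lemma}\label{l.imag}
Let $i\ne j$. Let $Z\in B(\Lambda_i)$ have weight $\Lambda_i-k\delta$, and suppose $\tilde e_lZ=0$ for $l\ne j$. For an orientation adapted to $k\delta+\alpha_i$, the form $h\mapsto c_Z(ht^{-k})$ is a nonzero multiple of $\omega_{ij}$.
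\end{lemma}

\begin{proof}
Write $V=V(\Lambda_i)$ and $v=v_{\Lambda_i}$. By Lemma \ref{l.bases}, $c_Z$ is a linear form on $V$ which kills $f_lV$ for $l\ne j$. For $l\ne i,j$ we have $f_lv=0$ and $h_lt^{-k}\in[f_l,\n^-]$, so $c_Z(h_lt^{-k}v)=0$. It remains to show that $c_Z(h_it^{-k}v)\ne0$.

Since $\langle\Lambda_i-k\delta,\alpha_i^\vee\rangle=1$, the component $Z'=\tilde f_iZ$ lies in $B(\Lambda_i)$. Its general module is indecomposable, of dimension vector $k\delta+\alpha_i$. By Theorem \ref{t.cc}, the vector $v'=(f_it^{-k})v$ satisfies $c_{Z'}(v')\ne0$.

The vector $v'$ has $\alpha_i^\vee$-weight $-1$, so $v'=f_iv''$ for some $v''$ of weight $\Lambda_i-k\delta$. By (C1) and (C2), $c_{Z'}\circ f_i$ is a multiple of $c_Z$. Hence $c_Z(v'')\ne0$. Finally,
\[
h_it^{-k}v=e_iv'=v''+f_ie_iv'',
\]
and $c_Z$ kills the last term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.base}(ii)]
Suppose $ht^{-k}$ is tangent. The tangent space is $\mathfrak b$-stable, and $[e_l,ht^{-k}]=-\alpha_l(h)e_lt^{-k}$. This gives (a). Condition (b) is empty for $i=j$. For $i\ne j$ it follows from Lemma \ref{l.imag}, since $c_Z\in\cI(e,w)$ when $Z\in B(\Lambda_i)\setminus B_w(\Lambda_i)$.

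Conversely, suppose $h$ satisfies (a) and (b). These conditions weaken as $w$ increases, so by \eqref{e.cap} we may assume $w=w^{ij}$. Write $v=v_{\Lambda_i}$. Let $\mathfrak l$ be the semisimple subalgebra generated by the $e_l,f_l$ with $l\ne i,j$. It kills $v$ and preserves $V_w(\Lambda_i)$. So it preserves
\[
\mathfrak t=\{\xi\in\g\mid\xi v\in V_w(\Lambda_i)\},
\]
which is the preimage of $T_eX_w$ by Theorem \ref{t.known}(ii).

Decompose $h=h'+\sum_Ch_C$. Here $C$ runs over the connected components of $I\setminus\{i,j\}$, the vector $h_C$ is a combination of the $h_l$ with $l\in C$, and $\alpha_l(h')=0$ for $l\ne i,j$. Let $\mathfrak l_C$ be the simple factor of $\mathfrak l$ corresponding to $C$.

If $h_C\ne0$, then $\alpha_l(h)\ne0$ for some $l\in C$. By (a), $e_lt^{-k}\in\mathfrak t$. The $\mathfrak l$-module $\mathfrak l_Ct^{-k}$ is irreducible, so $h_Ct^{-k}\in\mathfrak t$. It remains to prove $h't^{-k}\in\mathfrak t$.

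Suppose not. Then $h'\ne0$, so $i\ne j$ and $\omega_{ij}(h)=\omega_{ij}(h')\ne0$. Moreover, $h't^{-k}v$ gives a nonzero $\mathfrak l$-invariant vector in $V(\Lambda_i)/V_w(\Lambda_i)$. The set $B(\Lambda_i)\setminus B_w(\Lambda_i)$ has the character of this quotient, and it is a union of components of $B(\Lambda_i)$ as a crystal for $I\setminus\{j\}$. So it contains an element $Z$ of weight $\Lambda_i-k\delta$ with $\tilde e_lZ=0$ for $l\ne i,j$.

By (b), $\tilde e_iZ\ne0$. This element also lies outside $B_w(\Lambda_i)$, so $k\delta-\alpha_i$ is not a tangent weight, by part (i). Applying (a) to $h$ and to the tangent vectors $h_Ct^{-k}$, we get $\alpha_i(h)=0$ and $\alpha_i(h_C)=0$ for all $C$. Thus $\alpha_l(h')=0$ for all $l\ne j$. This forces $h'=0$, a contradiction.
\end{proof}

\section{Groups which are not simply laced}\label{s.fold}

In this section we prove Theorem \ref{t.fold}. Each simple reflection of $W$ is a product $s=\prod_{l\in O}\tilde s_l$ of commuting simple reflections of $\tilde W$, where $O$ is a $\sigma$-orbit. The embedding $W\subset\tilde W$ respects the Bruhat order and Demazure products, and $X_w\subseteq\tilde X_w$.

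\begin{lemma}\label{l.meet}
For $w\in W$, we have $\tilde X_w=\bigcap_{l\in O}\tilde X_{(s\tilde s_l)*w}$ as schemes.
\end{lemma}

\begin{proof}
By Theorem \ref{t.known}(i), it suffices to compare fixed points. Suppose $z\le(s\tilde s_l)*w$ for all $l\in O$. Write $z=(\prod_{l\in O'}\tilde s_l)z'$, where $O'\subseteq O$ and $z'$ is minimal in its coset under $\langle\tilde s_l\mid l\in O\rangle$. The lifting property gives $z'\le w$, and $\tilde s_lz'\le w$ for $l\in O'$. The intersection of a parabolic coset with a Bruhat interval has at most one maximal element \cite{Mar}. Hence $z\le w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.fold}]
Let $\rho\colon\tilde R_x\to R_x$ be restriction, which is surjective. It suffices to prove
\begin{equation}\label{e.fold}
\rho\big(\tilde\cI(x,w)\big)=\cI(x,w).
\end{equation}
The inclusion $\subseteq$ is clear. Fix a $d$-deep extension of $x$ in $W$. We prove \eqref{e.fold} in low degrees, for all $w$, by descending along the extension. This suffices because $d$ is arbitrary.

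At $y$, both ideals are the unit ideal if $y\not\le w$. Otherwise, the generators $A_{i,r}$ of Lemma \ref{l.end} are restrictions of functions $\tilde A_{l,r}$, where $l$ lies in the orbit corresponding to $i$. These vanish on $\tilde Y_{y,w}$ by the same bound on pole orders.

For the inductive step we may assume, by \eqref{e.inv}, that we pass from $sx$ to $x<sx$. Then $\tilde R_x=\tilde R_{sx}[\tilde\tau_l\mid l\in O]$, and $\rho(\tilde\tau_l)=\tau$. Let $g\in\cI(x,w)$ be of low degree, with leading term $\tau^mg_m$. We use Lemma \ref{l.step} for both groups.

If $m=0$, then $g\in\cI(sx,s*w)$ lifts to $\tilde\cI(sx,s*w)\subseteq\tilde\cI(x,w)$. If $m\ge1$, then $g_m\in\cI(sx,w)$. By induction and Lemma \ref{l.meet},
\[
g_m=\sum_{l\in O}\rho(a_l),\qquad a_l\in\tilde\cI\big(sx,(s\tilde s_l)*w\big).
\]
For each $l$ there is $b_l\in\tilde R_{sx}$ such that
\[
\tilde\tau_la_l+b_l\in\tilde\cI\big(s\tilde s_lx,(s\tilde s_l)*w\big)\subseteq\tilde\cI(x,w).
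\]
Subtracting from $g$ the appropriate homogeneous component of $\tau^{m-1}\sum_l\rho(\tilde\tau_la_l+b_l)$ lowers its $\tau$-degree. Induction on $m$ completes the proof.
\end{proof}

\section{Examples}\label{s.ex}

In this section we illustrate the role of the vertices $(i,r)$ and of indecomposability.

\begin{example}\label{ex.A1}
Let $G=SL_2$, $x=e$ and $w=s_0s_1s_0$. The expression $y=(s_0s_1)\,x\,(s_0s_1s_0)$ is a $3$-deep extension, with
\[
(\gamma_1,\dots,\gamma_5)=(\alpha_1,\ \alpha_1+\delta,\ \alpha_0,\ \alpha_0+\delta,\ \alpha_0+2\delta).
\]
The number $v_1(z)+3$ counts the letters $s_0$ in a reduced word for $z$. So $v_1(w_\varnothing)=1$. This value drops by one if $F$ meets $\{1,2\}$, and by one if $F$ meets $\{4,5\}$. The only minimal non-face whose weight has height at most $3$ is $\{1,(1,1)\}$, of weight $\alpha_1+\delta$. Hence $\alpha_0$, $\alpha_1$ and $\alpha_0+\delta$ are tangent weights, and $\alpha_1+\delta$ is not. Here an imaginary vertex is needed to exclude a real root.
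\end{example}

\begin{example}\label{ex.A2}
Let $G=SL_3$, $x=e$, $\beta=\alpha_0+\delta$ and $w=s_\beta=s_0s_1s_2s_1s_0$. Then $\beta$ is a curve weight. Let $M$ be a uniserial module with composition factors $S_1,S_0,S_2$, listed from the top. Then $J_wM=S_2\ne0$. So $M\oplus S_0$ has dimension vector $\beta$ and is not $w$-small. Thus Theorem \ref{t.cc} and Corollary \ref{c.small} fail for decomposable modules. By Proposition \ref{p.basis}, $X_w$ has nonzero equations of degree $\beta$, although $\beta$ is a tangent weight.

We can also find the imaginary directions of weight $\delta$. The roots $\delta-\alpha_l$ are curve weights, so condition (a) of Theorem \ref{t.base}(ii) is empty for $k=1$. The six components of $\cN_\delta$ have uniserial general modules, one for each ordering of $S_0,S_1,S_2$. Only the two with $S_0$ in the middle are not annihilated by $J_w$. Condition (b) therefore reads $\omega_1(h)=\omega_2(h)$, and the tangent space meets $\h t^{-1}$ in the line spanned by $(h_1+h_2)t^{-1}$.
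\end{example}

\end{document}
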